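\documentclass[10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.\ \ }}{\quad$\blacksquare$\medskip}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\n}{\mathfrak{n}}
\newcommand{\spl}{\mathfrak{sp}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\Gb}{\overline{G}}

\begin{document}
\title{\bf Chaos or conservation laws:\\ the Lyapunov spectrum of stochastic Hamiltonian systems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a Hamiltonian diffusion on a closed connected symplectic manifold has a non-constant smooth conserved quantity, or has a positive Lyapunov exponent on a set of positive volume, or is a random rotation of a coadjoint orbit of a compact Lie group. The Hamiltonians are arbitrary smooth functions: no hypoellipticity, ergodicity, or genericity is assumed. This follows from a description, valid on Poisson manifolds, of the Lyapunov spectrum in the directions that the Hamiltonians both generate and detect. These directions split into an isometric factor and factors on each of which the exponents are simple and non-zero. In the absence of drift we obtain a necessary and sufficient condition for the top exponent to vanish.
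\end{abstract}

\section{Introduction}

Hamiltonian systems driven by noise were studied systematically by Bismut~\cite{B81}, and were formulated on arbitrary Poisson manifolds by L\'azaro-Cam\'{\i} and Ortega~\cite{LO08}. The latter paper characterizes the conserved quantities of such systems and uses them to prove stability and to integrate the equations. It is natural to ask what happens when conserved quantities are missing. The answer suggested by classical mechanics is that the motion should be chaotic. For deterministic time-periodic systems this is false in general~\cite{AK70}, and it is very hard to prove in concrete cases. We show that it is true for the \emph{Hamiltonian diffusions}
\begin{equation}\label{sde}
\delta\Gamma=X_{h_0}(\Gamma)\,dt+\sum_{j=1}^r X_{h_j}(\Gamma)\,\delta B^j ,
\end{equation}
with one explicit family of exceptions. Here $B$ is a standard Brownian motion in $\R^r$ and $\delta$ is the Stratonovich differential.

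Earlier work on the exponents of conservative stochastic flows is of two main kinds. The first assumes that the noise is non-degenerate. Baxendale~\cite{Ba89} showed that vanishing exponents then force an invariant metric or an invariant family of subbundles, and Carverhill~\cite{C87} excluded these by a bracket condition on a frame bundle. Bracket conditions on the projective bundle likewise underlie~\cite{DKK04,BBP22,BW24}. The second kind treats particular systems, such as weakly perturbed planar Hamiltonians~\cite{BG02}, random shears~\cite{BCG23}, and billiards and standard maps with additive noise~\cite{DLG26}. In~\cite{DLG26} the systems with zero exponents are classified within those two families. Simplicity of the spectrum is known for cocycles whose range is assumed to be large in an algebraic sense~\cite{GR85,GM89,Bo88,BF25}.

Our starting point is that no such assumption is needed for~(\ref{sde}). The Hamiltonians are bounded functions, and this alone determines the linear isotropy of the group that they generate. We obtain the following results.
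\begin{description}
\item[(i)] On a closed connected symplectic manifold, every Hamiltonian diffusion has a non-constant smooth conserved quantity, or has a positive exponent on a set of positive volume, or is a random rotation of a compact coadjoint orbit (Theorem~\ref{tri}).
\item[(ii)] On any Poisson manifold and for any invariant probability measure, the top exponent is positive at almost every point on whose orbit the iterated brackets of the $h_j$ span an infinite-dimensional space (Theorem~\ref{spec}). On a closed symplectic manifold and for $h_0=0$, this condition is also necessary (Theorem~\ref{iff}).
\item[(iii)] We determine which exponents vanish on the \emph{reduced tangent space}. This is the tangent space to the orbit modulo the directions that the Hamiltonians do not detect. It is the sum of an isometric factor and of factors with simple, non-zero spectrum (Theorems~\ref{struct} and~\ref{spec}).
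\item[(iv)] If the symplectic form vanishes on $\pi_2(M)$ and the brackets span the cotangent space at a single point, then \emph{all} the exponents are non-zero almost everywhere on the open orbit of that point (Corollary~\ref{open}).
\end{description}
The results hold for every strength of the noise, but they give no lower bound on the exponents. We do not describe the exponents outside the reduced tangent space. For $r=0$ that space is zero, and the question is the deterministic one.

Several tools are borrowed. The use of the characteristic variety of a transitive Lie algebra comes from the theory of Cartan's pseudogroups~\cite{SS65,GQS70}, and we rely on Gabber's theorem~\cite{Ga81}. The dynamical input is Ledrappier's invariance principle~\cite{Le86}. We combine it with shifts of the Brownian path, as in Bismut's approach to the Malliavin calculus.

Section~\ref{s2} states the structure and spectrum theorems and derives their consequences for conserved quantities. Section~\ref{s3} gives examples. The spectrum theorem is proved in Section~\ref{s4} and the structure theorem, which involves no probability, in Section~\ref{s5}. The appendix states the quoted results (A1)--(A6).

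\medskip
\noindent{\bf Conventions:} Manifolds are finite dimensional, Hausdorff, and second countable. We write $X_f=\{\cdot,f\}$. The Brownian path is $w$, its law is $\PP$, and $\theta_t$ is the shift. A \emph{conserved quantity} is a smooth function in involution with $h_0,\dots,h_r$. By~\cite[\S3.1]{LO08} this is the same as being constant along the solutions of~(\ref{sde}).

\section{Hamiltonian diffusions and their Lie algebras}\label{s2}

Let $(M,\{\cdot,\cdot\})$ be a Poisson manifold and let $h_0,\dots,h_r\in C^\infty(M)$ have compact support. A system with a proper conserved quantity $H$ is brought to this form, on any compact range of $H$, by multiplying the $h_j$ by a cut-off function of $H$.

Let $\phi_t$ be the flow of~(\ref{sde}), and let $\Gb$ be the $C^\infty$ closure of the group generated by the flows of $X_{h_0},\dots,X_{h_r}$. By (A1), $\phi_t\in\Gb$ almost surely. A Borel probability measure $\rho$ is \emph{invariant} if $\Gb$ preserves it. The normalized Liouville measure of a closed symplectic manifold is an example. For $\rho$-almost every $x$, the top exponent
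\[
\lambda(x)=\lim_{t\to\infty}\frac1t\log\|D\phi_t(x)\|
\]
exists almost surely and is not random, by (A2).

\subsection{Elementary properties}

\begin{definition}
The \emph{Lie algebra of the diffusion} is the closure $\g$ in $C^\infty(M)$ of the span of the constants and the functions $h_j\circ g$, with $0\le j\le r$ and $g\in\Gb$.
\end{definition}

The space $\g$ is $\Gb$-invariant. By Trotter's formula, the flow of $X_f$ lies in $\Gb$ for every $f\in\g$. Differentiating along these flows shows that $\g$ is closed under the Poisson bracket.

More generally, call a Lie subalgebra $\g\subset C^\infty(M)$ \emph{admissible} if it contains the constants, each of its elements is constant outside a compact set, and it is invariant under the group $G$ generated by the flows of the $X_f$, $f\in\g$. By the orbit theorem~\cite{Su73,St74}, each orbit $O=Gx$ is a connected initial submanifold with
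\[
T_xO=\{X_f(x)\mid f\in\g\}.
\]
For the Lie algebra of the diffusion, these are also the orbits of the flows of $X_{h_0},\dots,X_{h_r}$. The \emph{momentum map} $J:M\to\g^*$, given by $J(x)(f)=f(x)$, is $G$-equivariant.

\begin{definition}
A point $x$ is \emph{rigid} if the space $\g|_O$ of restrictions to $O=Gx$ is finite dimensional.
\end{definition}

For the Lie algebra of the diffusion, $x$ is rigid exactly when the iterated brackets of the $h_j$ span a finite-dimensional space of functions on $O$. Indeed, such a space is invariant under the flows and closed under pointwise limits. The next lemma is a variant of a classical fact; compare~\cite{GGG00}.

\begin{lemma}\label{rigid}
Let $x$ be rigid and $m=\dim M$. Then $\g|_O=\R\oplus\mathfrak k$, where $\mathfrak k$ is compact semisimple of dimension at most $m(m+1)/2$, and $J$ maps $O$ onto a coadjoint orbit $\mathcal O\subset\mathfrak k^*$. If $\dim O=\dim\mathcal O$, then $J:O\to\mathcal O$ is a diffeomorphism.
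\end{lemma}

\begin{proof}
The action of $G$ on the Lie algebra $\g|_O$ preserves the supremum norm, and hence an inner product. So $\g|_O$ is the sum of its center and a compact semisimple algebra $\mathfrak k$. A central element is killed by every $X_f$ and is therefore constant on $O$. By equivariance, $J$ is a submersion of $O$ onto a coadjoint orbit. The algebra $\mathfrak k$ acts faithfully on this orbit by Killing fields of an invariant metric, which gives the bound. If the dimensions agree, $J$ is a covering, because the flows provide local trivializations. Finally, $\mathcal O$ is simply connected.
\end{proof}

We say that~(\ref{sde}) is a \emph{random rotation} if $M$ is a coadjoint orbit of a compact semisimple Lie group and the $h_j$ are restrictions of affine functions. In that case $\phi_t$ consists of isometries.

\subsection{The reduced tangent space and its spectrum}

Let $\g$ be admissible and put $v_f(x)=dJ(X_f(x))=\{\cdot,f\}(x)\in\g^*$. The \emph{reduced tangent space} is
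\[
V_x=\{v_f(x)\mid f\in\g\},\qquad\text{with symplectic form}\quad\omega(v_f,v_{f'})=\{f,f'\}(x).
\]
It is the quotient of $T_xO$ by the common kernel of the $df$, $f\in\g$. If $M$ is symplectic and $O$ is open, then $V_x=T_xM$.

That common kernel has constant rank on $O$. Its local leaf space $L$ is a symplectic manifold, which $J$ identifies with a subset of $\g^*$. We call $L$ the \emph{local model} at $x$. The elements of $\g$ are functions on $L$, their differentials span $T^*L$, and the flow of $X_f$ induces the Hamiltonian flow of $f$. Composing flows, we find $g_y\in G$, smooth in $y\in L$, with $g_yJ(x)=y$. Hence $G$-invariant distributions on $L$ are smooth and of constant rank. We refer to this as \emph{homogeneity}.

If $v_f(x)=0$, the flow of $X_f$ fixes $J(x)$ and induces a linear flow on $V_x$. The generators of these linear flows form the \emph{isotropy algebra} $\h_x\subset\spl(V_x)$. In analogy with the Carath\'eodory metric, set
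\begin{equation}\label{norm}
\|v\|=\sup\{|v(f)|\mid f\in\g,\ \sup\nolimits_M|f|\le1\},\qquad K_x=\{v\in V_x\mid\|v\|<\infty\}.
\end{equation}
These objects depend only on $J(x)$, and they are transported by every Poisson diffeomorphism that preserves $\g$. In particular, $\|\cdot\|$ is an $\h_x$-invariant norm on $K_x$. We write $\tau_v=\omega(v,\cdot)v$ for the infinitesimal transvection along $v$.

\begin{theorem}[Structure Theorem]\label{struct}
Let $\g$ be admissible and $x\in M$. There is an $\omega$-orthogonal decomposition $V_x=K_x\oplus W_1\oplus\dots\oplus W_k$, with $W_i\ne0$, such that:
\begin{description}
\item[(i)] $\h_x=\h_x|_{K_x}\oplus\spl(W_1)\oplus\dots\oplus\spl(W_k)$. The $W_i$ are the maximal non-zero subspaces contained in $\{v\in V_x\mid\tau_v\in\h_x\}$.
\item[(ii)] $K_x=\{v_f(x)\mid f\in\g'\}$ for an admissible subalgebra $\g'\subset\g$ with respect to which $x$ is rigid.
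\item[(iii)] $k=0$ if and only if $x$ is rigid.
\end{description}
\end{theorem}

The proof is in Section~\ref{s5}. From here to the end of Section~\ref{s4}, $\g$ is the Lie algebra of the diffusion. The derivative $D\phi_t$ maps $V_x$ to $V_{\phi_t(x)}$ and respects the decomposition, up to the order of the $W_i$.

\begin{theorem}[Spectrum Theorem]\label{spec}
Let $\rho$ be an invariant probability measure. For $\PP\times\rho$-almost every $(w,x)$, the Lyapunov exponents of $D\phi_t$ on $K_x$ are zero, and on each $W_i$ they are simple and non-zero. Consequently $D\phi_t(x)$ has at least $\frac12\sum_i\dim W_i$ positive exponents, and $\lambda(x)>0$ at $\rho$-almost every point that is not rigid.
\end{theorem}

The proof is in Section~\ref{s4}.

\subsection{Conserved quantities and vanishing exponents}

In this subsection $M$ is a closed connected symplectic manifold with its Liouville measure. Put $d(x)=\dim\g|_{Gx}$.

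Given a column $\ff=(f_1,\dots,f_d)^T$ of elements of $\g$, let $U_\ff$ be the set of $x$ such that $f_1,\dots,f_d$ are linearly independent on $Gx$. Equivalently, $\det\big(f_c(g_bx)\big)\neq0$ for some $g_1,\dots,g_d\in G$. Thus $U_\ff$ is open and $G$-invariant, and the function $d(\cdot)$ is lower semicontinuous. On $\Sigma_\ff=\{x\in U_\ff\mid d(x)=d\}$, every $f\in\g$ can be written uniquely as
\begin{equation}\label{coef}
f=a(f)\,\ff ,
\end{equation}
where $a(f)$ is a $G$-invariant row vector function. Solving the equations $f(g_by)=a(f)(y)\,\ff(g_by)$ by Cramer's rule shows that $a(f)$ is locally the restriction to $\Sigma_\ff$ of a smooth function.

\begin{theorem}[Chaos or Conservation Laws]\label{tri}
Every Hamiltonian diffusion on a closed connected symplectic manifold has at least one of the following properties:
\begin{description}
\item[(a)] it has a non-constant conserved quantity $u\in C^\infty(M)$;
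\item[(b)] $\lambda>0$ on a set of positive Liouville measure;
\item[(c)] it is a random rotation.
\end{description}
Moreover, if {\bf (b)} fails, then every point is rigid, and an open dense subset of $M$ is covered by invariant open sets on each of which
\begin{equation}\label{closure}
h_j=\sum_c a_j^c f_c,\qquad\{f_a,f_b\}=\sum_c C_{ab}^c f_c
\end{equation}
for some $f_1,\dots,f_d\in\g$. The coefficients are smooth and conserved on that set, and the $C_{ab}^c(x)$ are the structure constants of a compact Lie algebra.
\end{theorem}

\begin{proof}
Assume that {\bf (b)} fails. By Theorem~\ref{spec} and Lemma~\ref{rigid}, $d(x)\le1+m(m+1)/2$ almost everywhere. By lower semicontinuity this holds everywhere, and $d(\cdot)$ is locally constant on an open dense invariant set. There,~(\ref{closure}) follows from~(\ref{coef}) and Lemma~\ref{rigid}. It remains to prove that {\bf (a)} or {\bf (c)} holds. The point is to cut off the locally defined invariants in an invariant way.

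\smallskip
\emph{Step 1: an invariant positive definite matrix.} Let $d$ be the maximum of $d(\cdot)$, and choose $\ff$ of length $d$ with $U:=U_\ff\ne\emptyset$. Then $U=\Sigma_\ff$. On $U$ we have $X_{h_j}\ff=A_j\ff$, where $A=(A_0,\dots,A_r)$ is a tuple of smooth invariant matrix functions.

For $x\in U$, the group generated by the $e^{tA_j(x)}$ has the orbit $\ff(Gx)$, which is bounded and spans $\R^d$. So this group has compact closure. Let $S(x)$ be the average of $\ff(x)\ff(x)^T$ over the closure. The matrix $S(x)$ is positive definite and is a $G$-invariant function of $x$.

For any tuple $A$ of matrices, define operators on symmetric matrices by
\[
\ell_j(S)=A_jS+SA_j^T,\qquad\mathcal L_A=\sum_j\ell_j^2 .
\]
When $A=A(x)$, the $\ell_j$ are skew for a suitable inner product. Hence $\mathcal L_{A(x)}$ is diagonalizable, and the average above is the spectral projection onto its kernel.

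Choose $x_0\in U$ that minimizes the dimension of this kernel. For $A$ in a small open ball $\mathcal B$ around $A(x_0)$, let $\pi_A$ be the Riesz projection of $\mathcal L_A$ for a fixed small circle around $0$. It is smooth in $A$ and has constant rank. By minimality,
\begin{equation}\label{riesz}
S(x)=\pi_{A(x)}\big(\ff(x)\ff(x)^T\big)\qquad\text{whenever }x\in U\text{ and }A(x)\in\mathcal B .
\end{equation}

\emph{Step 2: the cut-off.} Let $\chi$ be a smooth function with compact support in $\mathcal B\times\{S>0\}$ and with $\chi(A(x_0),S(x_0))=1$. We claim that $\{x\in U\mid(A(x),S(x))\in\operatorname{supp}\chi\}$ is closed in $M$.

Let $x_n\to x$ with $x_n$ in this set. We may assume that $(A(x_n),S(x_n))\to(A',S')\in\operatorname{supp}\chi$. Since $A(gx_n)=A(x_n)$ for $g\in G$, we get $X_{h_j}\ff=A'_j\ff$ on $Gx$. So the span $N$ of $\ff(Gx)$ is invariant under the $A_j'$. The symmetric matrices with range in $N$ then form a subspace that is invariant under $\mathcal L_{A'}$, and hence under $\pi_{A'}$. By~(\ref{riesz}), this subspace contains $S'=\pi_{A'}(\ff(x)\ff(x)^T)$. As $S'>0$, we get $N=\R^d$, that is, $x\in U$. Now~(\ref{riesz}) gives $(A(x),S(x))=(A',S')$, which proves the claim.

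It follows that $u=\chi(A,S)$, extended by zero outside $U$, is a smooth conserved quantity with $u(x_0)=1$.

\smallskip
\emph{Step 3.} Suppose that {\bf (a)} fails. Then $u$ is constant, so $U=M$. The coefficients in~(\ref{coef}) are now conserved quantities on $M$, so they are constant too. Thus $\g$ is finite dimensional and restricts isomorphically to each orbit. By Lemma~\ref{rigid}, $\g=\R\oplus\mathfrak k$, and by~\cite{P57}, $G$ is the image of an action of the compact simply connected group of $\mathfrak k$. Smooth invariant functions separate the orbits of a compact group, so $M$ is a single orbit. Then $J$ is an immersion, and Lemma~\ref{rigid} gives {\bf (c)}.
\end{proof}

Without drift, rigidity is the only reason for the top exponent to vanish, and it is also sufficient.

\begin{theorem}\label{iff}
Suppose that $h_0=0$. For almost every $x\in M$, $\lambda(x)=0$ if and only if $x$ is rigid.
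\end{theorem}

\begin{proof}
One implication is in Theorem~\ref{spec}. For the other, note that countably many sets $\Sigma_\ff$ cover the rigid points, since the $f_c$ can be chosen among $1$ and the iterated brackets. It therefore suffices to consider a Lebesgue density point $x$ of some $\Sigma_\ff$. A smooth function that vanishes on $\Sigma_\ff$ near $x$ is flat at $x$. Hence the $2$-jet $\alpha(f)$ of $a(f)$ at $x$ is well defined, and $\alpha$ is a continuous linear map on $\g$ of finite rank.

For $g\in G$, write $\ff\circ g=T_g\ff$ on $\Sigma_\ff$. Then $a(f\circ g)=a(f)T_g$. So $\mathfrak i=\ker\alpha$ is $G$-invariant, and is an ideal of finite codimension. Its elements have zero $2$-jet at $x$, and hence at every point of $O=Gx$.

Filter $\g/\mathfrak i$ by the order of vanishing of $a(f)$ at $x$. This shows that every eigenvalue of $g$ on $\g/\mathfrak i$ is an eigenvalue of $T_g(x)$. The matrix $T_g(x)$ represents an isometry of $\g|_O$, so its eigenvalues have modulus one. Thus all the adjoint operators of $\g/\mathfrak i$ have imaginary spectrum.

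Let $H$ be the simply connected Lie group of the subalgebra of $\g/\mathfrak i$ generated by $h_1,\dots,h_r$. The tangent lift of $X_f$ to $TM|_O$ is complete and depends only on $f$ modulo $\mathfrak i$. Therefore $H$ acts on $TM|_O$~\cite{P57}, and $D\phi_t(x)$ is the action of the driftless diffusion $b_t$ on $H$ driven by $h_1,\dots,h_r$. Since the $X_{h_j}$ have bounded derivatives,
\[
\big|\log\|D\phi_t(x)\|\big|\le C\,\mathrm{dist}(e,b_t)
\]
for the Carnot--Carath\'eodory distance. By (A6) the right-hand side has mean $O(\sqrt t)$, and Fatou's lemma gives $\lambda(x)=0$.
\end{proof}

\section{Examples}\label{s3}

\subsection{A bracket condition at one point}

\begin{corollary}\label{open}
Let $M$ be a connected symplectic manifold of positive dimension. Suppose that the differentials of the $h_j$ and of their iterated brackets span $T^*_xM$ at one point $x$, so that $O=Gx$ is open. Unless the diffusion is a random rotation, $\lambda>0$ almost everywhere on $O$. If the symplectic form vanishes on $\pi_2(M)$, then all the exponents are non-zero almost everywhere on $O$.
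\end{corollary}

\begin{proof}
The orbit $O$ is relatively compact, and its normalized Liouville measure is invariant. We have $V_y=T_yM$ for $y\in O$. If $x$ is rigid, Lemma~\ref{rigid} shows that $O$ is a compact coadjoint orbit, so $O=M$ and the diffusion is a random rotation. Otherwise Theorem~\ref{spec} applies.

Suppose that $K_x\ne0$. By Theorem~\ref{struct}(ii) and Lemma~\ref{rigid}, the orbit of $\g'$ through $x$ is a closed, simply connected, symplectic submanifold of positive dimension. By Hurewicz's theorem it contains a sphere of non-zero area. So under the last hypothesis $K_x=0$, and by homogeneity $K_y=0$ on all of $O$.
\end{proof}

The hypothesis on $\pi_2$ holds for tori, cotangent bundles, and all exact symplectic manifolds.

\subsection{Surfaces}

Let $M$ be a closed connected surface. Then \emph{$\lambda>0$ on a set of positive area if and only if the $h_j$ are not in involution and the diffusion is not a random rotation of the sphere.}

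Indeed, Corollary~\ref{open} applies at any point where some $\{h_i,h_j\}$ is non-zero. Conversely, suppose that all the brackets vanish. Then the flow preserves each $X_{h_j}$. By recurrence, one exponent, and hence both, vanish almost everywhere on $\{X_{h_j}\ne0\}$. At almost every common zero of the $X_{h_j}$ their derivatives vanish as well, and there $D\phi_t$ is the identity.

\subsection{A system that is nowhere hypoelliptic}

Give $\mathbb T^4$, with angles $q_1,\dots,q_4$, a constant symplectic structure. Assume that the vector $b=(\{q_2,q_3\},\{q_3,q_1\},\{q_1,q_2\})$ is not proportional to a rational vector. Take as noise Hamiltonians $\cos q_a$ and $\sin q_a$ for $a=1,2,3$, and let $h_0$ be any function of $q_1,q_2,q_3$.

The orbits are the leaves of $b_1dq_1+b_2dq_2+b_3dq_3=0$. They have dimension three, so H\"ormander's condition fails at every point. They are dense, so every conserved quantity is constant. Since a torus is not a coadjoint orbit of a compact group, Theorem~\ref{tri} gives a positive exponent.

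\subsection{The discrete nonlinear Schr\"odinger equation with a random potential}

Fix the mass $\sum_{k=1}^n|z_k|^2=1$, where $n\ge2$, and divide by the global phase. On $\C P^{n-1}$ consider
\[
h_0=\sum_{k<n}\operatorname{Re}(z_k\bar z_{k+1})+\kappa Q,\qquad Q=\sum_k|z_k|^4,\qquad h_j=\varepsilon|z_j|^2\quad(1\le j\le n).
\]
\emph{For all non-zero $\kappa$ and $\varepsilon$, the $2n-2$ Lyapunov exponents are simple and non-zero almost everywhere.}

To see this, note that $\{h_j,\{h_{j+1},h_0\}\}$ is a non-zero multiple of $\operatorname{Re}(z_j\bar z_{j+1})$. Hence $\g$ contains all Hermitian forms, and therefore also $Q$. There is a single orbit, and $\h_x$ contains $\mathfrak u(n-1)$, which acts irreducibly. So $T_xM$ equals either $K_x$ or a single factor $W_1$. The point $x=[1:1:0:\dots:0]$ is critical for $Q$, and on the line $z_3=\dots=z_n=0$ the flow of $Q$ is a non-trivial shear near $x$. Thus $\h_x$ preserves no norm, and $T_xM=W_1$.

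\section{The Lyapunov spectrum}\label{s4}

We prove Theorem~\ref{spec}, assuming Theorem~\ref{struct}. A multiple exponent produces an equivariant family of measures on projective spaces. We show that these measures would have to be fixed by too large a part of the isotropy algebra. Since the equivariance holds only almost surely, we first need to know which Hamiltonians a typical noise path can reach.

\subsection{The jets reached by the noise}

Let $\n$ be the closed span of the constants and the functions $h_j\circ g$, with $j\ge1$ and $g\in\Gb$. It is $\Gb$-invariant, and hence an ideal of $\g$. The closed space $\n+\R h_0$ is invariant under the flows of all the $X_{h_j}$, so it equals $\g$. Therefore
\begin{equation}\label{derived}
\{\g,\g\}\subset\n .
\end{equation}
Write $j^2_x$ for the $2$-jet at $x\in M$. Let $\Delta^T_x(w)$ be the span of $j^2_x1$ and the jets $j^2_x(h_j\circ\phi_s)$, with $j\ge1$ and $0\le s\le T$. Put $\Delta_x(w)=\bigcup_T\Delta^T_x(w)$.

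\begin{lemma}\label{jets}
For $\PP\times\rho$-almost every $(w,x)$ we have $\Delta_x(w)=j^2_x\n$.
\end{lemma}

\begin{proof}
Clearly $\Delta_x(w)\subset j_x^2\n$. The flow property gives $\Delta_x(w)\supset\phi_T^*\Delta_{\phi_Tx}(\theta_Tw)$. The map $(w,x)\mapsto(\theta_Tw,\phi_Tx)$ preserves $\PP\times\rho$, so the dimensions of the two sides have the same law. Hence
\begin{equation}\label{delta}
\Delta_x(w)=\phi_T^*\Delta_{\phi_Tx}(\theta_Tw)\qquad\text{almost everywhere.}
\end{equation}

Let $\epsilon_T$ be the probability that $\Delta^T_x(w)\ne\Delta_x(w)$, so that $\epsilon_T\to0$. Let $w'$ agree with $w$ up to time $T$ and have independent increments afterwards. With probability at least $1-2\epsilon_T$ we have $\Delta_x(w)=\Delta_x(w')$. By~(\ref{delta}), this implies $\Delta_y(\theta_Tw)=\Delta_y(\theta_Tw')$, where $y=\phi_Tx$. The triple $(y,\theta_Tw,\theta_Tw')$ has law $\rho\times\PP\times\PP$. Letting $T\to\infty$, we conclude that $\Delta_y(w)$ is almost surely a subspace $\Delta_y$ that does not depend on $w$.

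Push $\rho$ forward by $y\mapsto\Delta_y$ to the Grassmann bundle of the space of $2$-jets. The stabilizer of this measure in $\Gb$ is closed. By~(\ref{delta}) it contains $\phi_T$ almost surely for each $T$, so it equals $\Gb$ by (A1). Thus, for each $g\in\Gb$ and almost every $x$, the space $\Delta_x=g^*\Delta_{gx}$ contains $j^2_x(h_j\circ g)$ for $j\geq1$. A countable dense set of elements $g$ gives the result.
\end{proof}

\subsection{Proof of Theorem~\ref{spec}}

\noindent\emph{Step 1: norms and measurability.} We work over the compact metrizable space $J(M)\subset\g^*$, on which $\Gb$ acts preserving $J_*\rho$. The objects $V_p$, $\omega$, and $\h_p$ are obtained by linear algebra from the values at $p$ of the brackets of a countable dense subset of $\g$. So they are Borel in $p$. By Theorem~\ref{struct}(i), the same is true of the finite set $\{W_i\}$ and of $K_p$. Fix a Riemannian metric on $M$ and put
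\[
|v|_p=\inf\{\sup\nolimits_M|X_f|\mid f\in\g,\ v_f=v\text{ at }p\}.
\]
This is a Borel norm on $V_p$, and $|gv|_{gp}\le\sup_M\|Dg\|\,|v|_p$ for $g\in\Gb$. So the cocycle on $V$ is log-integrable. By (A2), its exponents are those of the corresponding subquotient of $D\phi_t$. On $K_p$ the cocycle preserves the Borel norm~(\ref{norm}), so the exponents there vanish.

The spectrum on each $W_i$ is symmetric about $0$, and $\dim W_i$ is even. A zero exponent would therefore be multiple. It remains to prove simplicity.

\smallskip
\noindent\emph{Step 2: an equivariant family of measures.} Let $Y$ be the space of pairs $y=(p,W)$, where $W$ is one of the factors $W_i$ at $p$. The measure $\tilde\rho=\int\sum_i\delta_{(p,W_i)}\,dJ_*\rho(p)$ is finite and $\Gb$-invariant. Take two-sided Brownian paths, and consider the invertible map $(w,y)\mapsto(\theta_1w,\phi_1y)$, which preserves $\PP\times\tilde\rho$.

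Suppose that the invariant set $\Xi$ on which the spectrum on $W$ is not simple has positive measure. On $\Xi$, let $\mu$ be the largest multiple exponent, so that $\mu\ge0$. Let $E\subset E'$ be the sums of the Oseledets spaces with exponents $>\mu$ and $\ge\mu$ respectively. Then $\dim E'/E\ge2$, and all the exponents on $E'/E$ are equal. If $\mu>0$, then $E'$ is isotropic. If $\mu=0$, then $E'$ is the symplectic orthogonal of $E$ in $W$.

The set $\Xi$ and the spaces $E,E'$ are determined by backward growth rates. So they depend only on $y$ and on the past of $w$. Under $\PP\times\tilde\rho$ conditioned on $\Xi$, the variable $z=(p,W,E,E')$ is therefore independent of the future of $w$, and its law $\eta$ is stationary for $\phi_1$. By (A3) there are probability measures $\nu_z$ on the projective spaces of $E'/E$ such that, for $\eta$-almost every $z$ and all $n\ge1$,
\begin{equation}\label{equiv}
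\phi_n\nu_z=\nu_{\phi_nz}\qquad\text{almost surely.}
\end{equation}
The law of $p$ under $\eta$ is absolutely continuous with respect to $J_*\rho$. We can thus fix $z$ satisfying~(\ref{equiv}), together with a point $x\in J^{-1}(p)$ at which the conclusion of Lemma~\ref{jets} holds almost surely. Fix also $n$ such that $\Delta^n_x(w)=j^2_x\n$ with positive probability.

\smallskip
\noindent\emph{Step 3: shifting the path.} Let $\gamma_1,\gamma_2,\dots$ be smooth paths in $\R^r$ that start at $0$ and whose derivatives are dense in $L^2([0,n];\R^r)$. For $u\in\R^l$, let $\phi^u_s$ be the flow of~(\ref{sde}) driven by $B+\sum_{i\le l}u_i\gamma_i$. By (A1) it has a version that is smooth in $u$. This version lies in $\Gb$, by the Cameron--Martin theorem and continuity. Put $\psi_u=(\phi_n^0)^{-1}\circ\phi_n^u$. Variation of constants gives
\begin{equation}\label{var}
\partial_{u_i}\psi_u=D\psi_u\,X_{f_i^u},\qquad f_i^u=\sum_{j=1}^r\int_0^n\dot\gamma_i^j(s)\,h_j\circ\phi^u_s\,ds\ \in\ \n .
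\end{equation}
In particular, $\psi_u$ preserves the orbit of $x$, and for small $u$ it acts on the local model $L$.

For $l$ large, the jets at $x$ of $1,f_1^0,\dots,f_l^0$ span $j^2_x\n$ with positive probability. By the Cameron--Martin theorem,~(\ref{equiv}) holds with $\phi_n^u$ in place of $\phi_n$, almost surely for each $u$. By Fubini's theorem we can fix a path $w$ for which the jets span and
\begin{equation}\label{fub}
\psi_u\nu_z=(\phi^0_n)^{-1}\nu_{\phi_n^0\psi_uz}\qquad\text{for almost every }u\in\R^l .
\end{equation}

Consider the smooth map $\Psi(u)=\psi_uz$, with values in the bundle of triples of subspaces of $TL$. The lift of $X_f$ to this bundle, evaluated at $z$, depends only on $j^2_xf$. For small $u$, the jets of $1,f_1^u,\dots,f^u_l$ still span $j^2_x\n$. So by~(\ref{var}), $\Psi$ has constant rank near $0$.

The left-hand side of~(\ref{fub}) is continuous in $u$, and the right-hand side is a function of $\Psi(u)$. In constant rank coordinates, Fubini's theorem shows that $\psi_u\nu_z$ is constant on almost every local fiber of $\Psi$. By continuity it is constant on every local fiber. Thus $\psi_u\nu_z=\nu_z$ on the fiber through $0$.

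\smallskip
\noindent\emph{Step 4: the contradiction.} Let $A\in\spl(W)$ preserve $E$ and $E'$. By Theorem~\ref{struct}(i), $A\in[\h_p,\h_p]$. By~(\ref{derived}), $A$ is the generator attached to some $f\in\n$ with $v_f(x)=0$. Choose $\dot u\in\R^l$ such that $\sum\dot u_if_i^0$ has the same $2$-jet as $f$, up to a constant. Then $\dot u$ is tangent to the fiber of $\Psi$ through $0$. Hence $A$ is tangent to a curve in the stabilizer of $\nu_z$. This stabilizer is a closed subgroup of $GL(V_p)$, so it contains $e^{tA}$.

These operators $A$ induce all of $\mathfrak{gl}(E'/E)$ if $\mu>0$, and all of $\spl(E'/E)$ if $\mu=0$. Since $\dim E'/E\ge2$, in both cases they induce finitely many square-zero operators whose kernels meet only in $0$. By Poincar\'e recurrence, a probability measure on projective space that is invariant under the flow of a square-zero operator is carried by the kernel of that operator. So $\nu_z$ is carried by the empty set, which is absurd.\quad$\blacksquare$

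\section{Proofs and auxiliary results}\label{s5}

In this section $\g$ is any admissible algebra. We fix $x$, and write $O$, $L$, $V$, $\h$ for the orbit, the local model, the reduced tangent space, and the isotropy algebra. The superscript $\omega$ denotes the symplectic orthogonal. We use twice the following remark: if the flow of a vector field preserves a foliation and the field is tangent to a leaf at one point, then the flow preserves that leaf.

\subsection{Lie algebras that contain transvections}

The argument for the next lemma is classical.

\begin{lemma}\label{trans}
Let $N$ be a real symplectic vector space and $\mathfrak s\subset\spl(N)$ a subalgebra. Suppose that $R=\{v\in N^\C\mid\tau_v\in\mathfrak s^\C\}$ spans $N^\C$. Then there is an orthogonal decomposition $N^\C=\bigoplus U_i$ with $\mathfrak s^\C=\bigoplus\spl(U_i)$, and $\mathfrak s$ is its own normalizer in $\spl(N)$. The square-zero elements of $\mathfrak s$ have no common non-zero null vector. In particular, no non-zero invariant subspace of $N$ carries an invariant norm.
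\end{lemma}

\begin{proof}
Identify $\spl(N^\C)$ with $S^2N^\C$, so that $\tau_v=v^2$. The bracket $[u^2,v^2]$ is a fixed non-zero multiple of $\omega(u,v)\,uv$. Let $U$ be maximal among the subspaces contained in $R$, so that $S^2U\subset\mathfrak s^\C$.

Suppose that $v\in R$ is not orthogonal to $U$. Then $uv\in\mathfrak s^\C$ for all $u\in U$ with $\omega(u,v)\ne0$, and hence for all $u\in U$. So $U+\C v\subset R$, and $v\in U$ by maximality. This shows that $R\subset U\cup U^\omega$. As $R$ spans, $U$ is symplectic.

It follows that the maximal subspaces $U_i$ are mutually orthogonal, that $R=\bigcup U_i$, and that $\bigoplus\spl(U_i)\subset\mathfrak s^\C$. The identity component of the normalizer preserves $R$, and hence each $U_i$. This gives the first two claims.

Complex conjugation permutes the $U_i$. If $U_i=\overline{U_i}$, use the elements $\tau_u$ with $u\in U_i$ real. Otherwise use $\tau_u+\tau_{\bar u}$ with $u\in U_i$. These elements of $\mathfrak s$ have square zero and no common null vector. Finally, if $A^2=0$, then $e^{tA}v=v+tAv$ is bounded only when $Av=0$.
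\end{proof}

\subsection{The characteristic distribution}

Let $\mathcal J^k$ be the set of $k$-jets on $L$ of elements of $\g$, and let $\g_k\subset S^kT^*L$ be the kernel of the surjection $\mathcal J^k\to\mathcal J^{k-1}$. By homogeneity these are smooth vector bundles. We have $\g_1=T^*L$, and $\omega$ identifies $\g_2$ with the isotropy algebra. We also note:
\begin{quote}
$(\star)$ If the principal symbol of a differential operator of order $k$ on $L$ annihilates $\g_k$ at every point, then one can add an operator of lower order so that the sum annihilates $\g$.
\end{quote}
Indeed, the operator defines a linear form on $\mathcal J^k$ that factors through $\mathcal J^{k-1}$, and this form extends smoothly to all $(k-1)$-jets.

Taking the bracket with a function $f\in\g$ such that $v_f(x)=v$ shows that $\partial_v\g_k\subset\g_{k-1}$ at $J(x)$, for every $v\in V$. So the annihilators of the $\g_k$ form a homogeneous ideal $I$ in the symmetric algebra of $V$. Its complex zero set is
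\[
Z=\{\xi\in(V^\C)^*\mid\xi^k\in\g_k^\C\text{ for all }k\}.
\]
This cone is invariant under conjugation. Put
\[
D=\{v\in V\mid\xi(v)=0\text{ for all }\xi\in Z\},\qquad P=D^\omega .
\]
By the Nullstellensatz, there is $m_0$ such that $v^{m_0}\in I$ for all $v\in D$. Since $\xi^2\in\g_2^\C$ for $\xi\in Z$,
\begin{equation}\label{span}
P^\C\text{ is spanned by vectors }v\text{ with }\tau_v\in\h^\C .
\end{equation}
The same construction at every point defines $G$-invariant smooth distributions, still denoted by $D$ and $P$.

\begin{lemma}\label{int}
The distribution $D$ is integrable. If $x$ is not rigid, then $P\ne0$.
\end{lemma}

\begin{proof}
Take coordinates $y$ on $L$ centered at $J(x)$. Let $\mathcal D$ be the ring of differential operators with coefficients in $\R[[y]]$, filtered by order. Its graded ring $\R[[y]][\xi]$ is commutative and Noetherian. Let $\mathcal I\subset\mathcal D$ be the left ideal that annihilates the Taylor series of all $f\in\g$.

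Let $Y_1,Y_2$ be sections of $D$. Apply $(\star)$ to $Y_i^{m_0}$ and take Taylor series. This shows that the symbols of $Y_1$ and $Y_2$ lie in the radical of $\operatorname{gr}\mathcal I$. By (A4), so does the symbol $\sigma$ of $[Y_1,Y_2]$. Thus, for some $k$, there is an operator in $\mathcal I$ of order at most $k$ whose symbol of order $k$ is $\sigma^k$. Apply it to the functions in $\g$ with zero $(k-1)$-jet and evaluate at $0$. We get $v^k\in I$ for $v=[Y_1,Y_2](0)$, so $v\in D$. By homogeneity, $D$ is involutive.

If $P=0$, then $D=V$ and $\g_{m_0}=0$. By $(\star)$, the $(m_0-1)$-jet of any $f\in\g$ then satisfies a linear ordinary differential equation along every curve. As $O$ is connected, $f|_O$ is determined by this jet at one point. So $x$ is rigid.
\end{proof}

The next lemma is the step at which the boundedness of the Hamiltonians is decisive.

\begin{lemma}\label{symp}
$D\cap P=0$.
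\end{lemma}

\begin{proof}
Put $E=D\cap P$ and suppose that $E\ne0$. The distribution $E$ is the kernel of the restriction of $\omega$ to the leaves of $D$. It has constant rank, so it is integrable.

Locally, $D$ is the common kernel of the differentials of functions $a_1,\dots,a_l$ on $L$, and the fields $X_{a_i}$ span $P$. For $f\in\g$, the flow of $X_f$ preserves $D$. Therefore $\{f,a_i\}$ is constant along the leaves of $D$. Regarded as an element of $\g^*$, the vector $X_{a_i}$ is the functional $f\mapsto\{f,a_i\}$. We conclude that \emph{$P$, as a subspace of $\g^*$, is constant along the leaves of $D$.}

Let $\Lambda\subset O$ be the leaf through $x$ of the foliation $(dJ)^{-1}E$. Since $E\subset D$ and $E\subset P$, the set $J(\Lambda)$ lies in the finite-dimensional affine space $J(x)+P$. Let $J(x)+P'$ be its affine span, so that $E\subset P'\subset P$.

The set $J(\Lambda)$ is bounded, because every $f\in\g$ is bounded. The stabilizer $G_\Lambda$ of $\Lambda$ in $G$ is transitive on $\Lambda$. It acts affinely on $J(x)+P'$ and preserves the convex hull of $J(\Lambda)$. It therefore fixes the barycenter of this hull and preserves the Euclidean structure given by its inertia tensor. By transitivity, $J(\Lambda)$ lies on a sphere in $J(x)+P'$.

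If $v_f(x)=0$, then $X_f(x)$ is tangent to $\Lambda$, so the flow of $X_f$ lies in $G_\Lambda$. Hence $P'$ is $\h$-invariant and carries an invariant norm. The same is then true of the subspace $P'/E$ of the symplectic space $P/E$. By~(\ref{span}), Lemma~\ref{trans} applies to the action of $\h$ on $P/E$, and it gives $P'=E$.

But $dJ$ maps $T_x\Lambda$ onto $E$. So $J(\Lambda)$ contains an open subset of the affine space $J(x)+P'$, whose dimension is positive. Such a set cannot lie on a sphere.
\end{proof}

\subsection{Proof of Theorem~\ref{struct}}

\noindent\emph{Step 1: induction.} We claim that there are an admissible subalgebra $\g'\subset\g$ of finite codimension, for which $x$ is rigid, and an orthogonal splitting $V=V'\oplus W$, such that
\begin{equation}\label{ind}
V'=\{v_f(x)\mid f\in\g'\},\qquad W^\C\text{ is spanned by vectors }v\text{ with }\tau_v\in\h^\C .
\end{equation}
We argue by induction on $\dim V$. If $x$ is rigid, take $\g'=\g$.

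Otherwise, Lemmas~\ref{int} and~\ref{symp} give an $\h$-invariant orthogonal splitting $V=D\oplus P$ with $P\ne0$. By~(\ref{span}), Lemma~\ref{trans} applies to $\h\cap\spl(P)$. This algebra is normalized by $\h|_P$, so it equals $\h|_P$. Hence $\h=\h|_D\oplus\h|_P$.

Let $F\subset O$ be the leaf of $(dJ)^{-1}D$ through $x$, and put $\g^F=\{f\in\g\mid v_f(x)\in D\}$. This is the set of $f\in\g$ whose flow preserves $F$. So $\g^F$ is an admissible subalgebra of finite codimension. Since $D$ is symplectic, restriction of functionals identifies $D$ with the reduced tangent space of $\g^F$ at $x$. The isotropy algebra of $\g^F$ is $\h|_D$, which is contained in $\h$. The induction hypothesis gives $\g'\subset\g^F$ and $D=V'\oplus W'$. Taking $W=W'\oplus P$ proves the claim.

\smallskip
\noindent\emph{Step 2: $V'=K_x$.} Let $O'$ be the orbit of $\g'$ through $x$. The space $\g|_{O'}$ is finite dimensional, because $\g'|_{O'}$ is and $\g'$ has finite codimension. A vector $v\in V'$ is differentiation along a vector tangent to $O'$, so it defines a linear form on $\g|_{O'}$. Thus $|v(f)|\le C\sup_{O'}|f|$, and $V'\subset K_x$.

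Conversely, apply Lemma~\ref{trans} to $\h\cap\spl(W)$. Its square-zero elements have common kernel $V'$ in $V$. They vanish on $K_x$, since $K_x$ carries an invariant norm. So $K_x=V'$.

In particular, $W=K_x^\omega$ is $\h$-invariant. By Lemma~\ref{trans} again,
\[
\h=\h|_{K_x}\oplus\h|_W,\qquad(\h|_W)^\C=\bigoplus\spl(U_i),\qquad W^\C=\bigoplus U_i .
\]

\noindent\emph{Step 3: the $U_i$ are real.} Suppose that $U_i\ne\overline{U_i}$. The real part of $U_i\oplus\overline{U_i}$ has a complex structure $\mathsf j$ that commutes with $\h$. Since $U_i$ is orthogonal to $\overline{U_i}$, we have $\omega(\mathsf ju,v)=\omega(u,\mathsf jv)$. Fix a non-zero vector $v$ in this real space. For every $A\in\h$,
\[
\omega(A\mathsf jv,\mathsf jv)=-\omega(Av,v).
\]
In other words, $v^2+(\mathsf jv)^2$ annihilates $\g_2$.

Use the elements $g_y$ to extend $v$ and $\mathsf jv$ to vector fields $Y_1,Y_2$ on $L$. Then $Y_1(y)$ is a non-zero vector of $K_y^\omega$ at every $y$. By $(\star)$, and because $\g$ contains the constants, there is a vector field $Y_0$ such that
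\[
(Y_1^2+Y_2^2+Y_0)f=0\qquad\text{for all }f\in\g .
\]
Choose $y\in L$ at which the Lie algebra generated by $Y_0,Y_1,Y_2$ has maximal rank, and let $N$ be a local integral manifold of this algebra through $y$. On $N$ the operator satisfies H\"ormander's condition. By (A5),
\[
|Y_1f(y)|\le C\sup_N|f|\le C\sup_M|f|\qquad\text{for all }f\in\g .
\]
So $Y_1(y)\in K_y\cap K_y^\omega=0$, a contradiction.

\smallskip
\noindent\emph{Step 4: conclusion.} Each $U_i$ is the complexification of a subspace $W_i$, and $\h$ has the form stated in (i). If $\tau_v\in\h$ with $v$ real, then $\tau_v$ vanishes on $K_x$ and preserves each $W_i$. This forces $v\in\bigcup W_i$ or $v=0$, which completes (i). Part (ii) follows from~(\ref{ind}) and Step 2. If $x$ is rigid, then $W=0$ by construction. If it is not, then $W\supset P\ne0$. This proves (iii).\quad$\blacksquare$

\section{Appendix: quoted results}

\noindent{\bf (A1) Stochastic flows}~\cite{Ku90,Ki88}. A Stratonovich equation with smooth, compactly supported vector fields generates a flow of diffeomorphisms. The flow depends smoothly on parameters that enter the fields smoothly. The random variables $\sup_{t\le1}\sup_M\log^+\|(D\phi_t)^{\pm1}\|$ are integrable. In the $C^\infty$ topology, the support of the law of $\phi_t$ is the closure of the set of time-$t$ maps of $X_{h_0}+\sum_{j\geq1} u_j(s)X_{h_j}$, with $u$ piecewise constant. In particular, $\Gb$ is the smallest closed group that contains $\phi_t$ almost surely for every $t>0$.

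\medskip
\noindent{\bf (A2) Exponents}~\cite{A98,Ki86}. A linear cocycle $A$ with $\log^+\|A^{\pm1}\|$ integrable has Lyapunov exponents almost everywhere, and an Oseledets splitting if the base is invertible. For independent random maps, the exponents do not depend on the noise. The exponents of a measurable invariant subquotient occur, with multiplicity, among those of the cocycle. Poincar\'e recurrence has two further consequences. First, two measurable norms for which the cocycle is log-integrable give the same exponents. Second, if a measurable symplectic form is preserved, then Oseledets spaces are orthogonal unless their exponents sum to zero.

\medskip
\noindent{\bf (A3) The invariance principle}~\cite[Corollary 2]{Le86}; see also~\cite{C87,DLG26}. Let independent, identically distributed random maps $\phi$ act on a standard Borel space with a stationary probability measure $\eta$. Let $A(\phi,z)$ be a log-integrable linear cocycle whose largest and smallest exponents coincide almost everywhere. Then there is a measurable family $\nu_z$ of probability measures on projective space such that $A(\phi,z)\nu_z=\nu_{\phi z}$ for almost every $(\phi,z)$.

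\medskip
\noindent{\bf (A4) Gabber's theorem}~\cite{Ga81}. Let $\mathcal D$ be a filtered ring whose graded ring is a commutative Noetherian $\mathbb Q$-algebra, and let $\mathcal I$ be a left ideal. Then the radical of $\operatorname{gr}\mathcal I$ is closed under the Poisson bracket induced by commutators.

\medskip
\noindent{\bf (A5) H\"ormander's theorem}~\cite{H67}. If the Lie algebra generated by $Y_0,Y_1,Y_2$ spans the tangent spaces of $N$, then every distributional solution of $(Y_1^2+Y_2^2+Y_0)f=0$ is smooth. By the closed graph theorem, the derivatives of a bounded solution at a given point are bounded by a constant times $\sup_N|f|$.

\medskip
\noindent{\bf (A6) Groups of polynomial growth}~\cite{Gu73,J73}, \cite[Chapter VIII]{VSC92}. A connected Lie group whose adjoint operators all have imaginary spectrum has polynomial volume growth. On such a group, the driftless diffusion $b_t$ driven by generators of the Lie algebra satisfies Gaussian upper bounds for the Carnot--Carath\'eodory distance. In particular, $\mathbb E\,\mathrm{dist}(e,b_t)=O(\sqrt t)$.

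\end{document}
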